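\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{An Exponential Bound for Ramsey Graphs of Large Girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $r$, there is a constant $C$ such that, for every $k\ge3$, some graph of girth $k$ with at most $C^k$ vertices contains a monochromatic $k$-cycle in each $r$-colouring of its edges. The graph may be taken to have maximum degree at most $C$. The exponential dependence on $k$ is best possible. The existence of such graphs was a question of Erd\H{o}s, and the previous bound on their order, due to H\`an, Retter, R\"odl, and Schacht, was $\exp(O(k^3\log k))$. Our construction adds random edges to an algebraic graph of large girth in which many pairs of vertices at distance $k-1$ stay at that distance inside any dense subgraph.
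\end{abstract}

\section{Introduction}

A graph can force a monochromatic copy of $H$ in every colouring of its edges while being, at small scales, no denser than $H$ itself. The first results of this kind, due to Folkman~\cite{Fol} and to Ne\v{s}et\v{r}il and R\"odl~\cite{NR}, concern cliques. For cycles, Erd\H{o}s~\cite{Erd} asked whether, for all $r$ and $k$, there is a graph of girth $k$ whose every $r$-edge-colouring contains a monochromatic $C_k$. R\"odl and Ruci\'nski~\cite{RR} showed that there is, using their work on Ramsey properties of random graphs. A far-reaching generalisation, the girth Ramsey theorem, was proved by Reiher and R\"odl~\cite{ReiRod}.

Let $f_r(k)$ be the smallest order of such a graph. The problem of estimating $f_r(k)$ was taken up by H\`an, Retter, R\"odl, and Schacht~\cite{HRRS}. By applying the hypergraph container method to a random graph, they proved that
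\[
 f_r(k)\le k^{15k^3}R^{10k^2},
\]
where $R$ is the $r$-colour Ramsey number of $C_k$. For fixed $r$, this is $\exp(O(k^3\log k))$, and we know of no better bound in the literature. The lower bound is only exponential in $k$.

A heuristic calculation suggests that random graphs cannot close this gap. In a random $n$-vertex graph of average degree $d$, an edge lies in about $d^{j-1}/n$ cycles of length $j$. The Ramsey property calls for exponentially many $k$-cycles per edge, whereas shorter cycles can be deleted only if there are few of them per edge. Together, these force $d=\exp(\Omega(k))$ and $n=\exp(\Omega(k^2))$.

Our main result shows that the exponential lower bound gives the right order of growth, for both even and odd cycles, and that bounded degrees suffice.

\begin{thm}\label{thm:main}
For every $r\ge2$, there is a constant $C$ such that, for every $k\ge3$, there is a graph of girth $k$, with at most $C^k$ vertices and maximum degree at most $C$, whose every $r$-edge-colouring contains a monochromatic copy of $C_k$.
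\end{thm}

\subsection{The order of growth}

We recall the standard lower bound. An $r$-degenerate graph is a union of $r$ forests, so every graph as in Theorem~\ref{thm:main} has a subgraph of minimum degree at least $r+1$. In this subgraph, the non-backtracking walks of length $\lfloor(k-1)/2\rfloor$ from a given vertex have distinct endpoints.

\begin{cor}
For all $r\ge2$ and $k\ge3$, we have $r^{\lfloor(k-1)/2\rfloor}\le f_r(k)\le C(r)^k$. In particular, $\log f_r(k)=\Theta_r(k)$.
\end{cor}

We do not determine the base of the exponential. Our constant $C(r)$ is enormous, and the bound of~\cite{HRRS} remains the better one when $r$ is large compared with $k$.

\subsection{Tools and earlier ideas}

The proof uses three deep results, each stated where it is needed. They are the Ramanujan graphs of Lubotzky, Phillips, and Sarnak~\cite{LPS}, a form of the Kadison--Singer theorem~\cite{MSS} due to Kyng, Luh, and Song~\cite{KLS}, and property~(T) for elementary matrix groups, due to Ershov and Jaikin-Zapirain~\cite{EJ}.

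We also borrow several known ideas. Our generators describe steps in Bruhat--Tits buildings, as in the construction of Ramanujan complexes~\cite{LSV}, and Lemma~\ref{lem:words} is a version of the classical estimate of a spectral radius by Harish-Chandra's spherical function. The splitting of expanders into expanders was studied by Frieze and Molloy~\cite{FM}. Lemma~\ref{lem:sets} uses the usual density increment for finding a pair with no sparse subpairs (see~\cite{PRR}), and Section~\ref{sec:marking} uses dependent random choice (see~\cite{FS}).

\subsection{Organisation of the paper}

Section~\ref{sec:technical} states our main technical result, Theorem~\ref{thm:base}, and derives Theorem~\ref{thm:main} from it. Section~\ref{sec:generators} establishes three properties of a set of matrices, which are used in Section~\ref{sec:construction} to build the graph promised by Theorem~\ref{thm:base}. The two main properties of this graph are verified in Sections~\ref{sec:walks} and~\ref{sec:cycles}.

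\section{The main technical result}\label{sec:technical}

\subsection{Motivation}

We argue by induction on the number of colours. Suppose that $G'$ works for $r-1$ colours. We take a large graph $B$ and place many random copies of $G'$ on its vertex set, so that adjacent vertices of $G'$ typically land at distance exactly $k-1$ in $B$. Some colour, say red, is dense in $B$. If the ends of an edge of $G'$ are joined by a red path of length $k-1$ in $B$, then that edge cannot be red. We shall find a copy of $G'$ in which this happens for nearly all edges inside a large set of vertices. This leaves $r-1$ colours there.

The difficulty lies in constructing $B$. The relevant pairs must be joined by a path of length $k-1$ in an arbitrary dense subgraph, but by no shorter path in $B$. Each vertex of $B$ will have two coordinates. The first lies in a coset space of a group of matrices with polynomial entries, and degrees of polynomials bound distances from below. The second lies in a Ramanujan graph, which removes the short cycles. What makes this possible is that the girth of this Ramanujan graph is larger, by a constant factor, than its mixing time.

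\subsection{Ports and planted copies}

Throughout the paper, we let
\[
 h=\lfloor(k-1)/2\rfloor\qquad\text{and}\qquad h'=\lceil(k-1)/2\rceil.
\]
A cycle is \emph{short} if its length is less than $k$. In multigraphs, loops and pairs of parallel edges count as short cycles.

Let $B$ be a bipartite graph with two sides of equal size, numbered $0$ and $1$. A \emph{port system} for $B$ consists of a finite set $\Gamma$ of \emph{centres} and, for each $\sigma\in\Gamma$ and $j\in\{h,h'\}$, a finite probability space of \emph{ports of type $j$ at $\sigma$}. Each such port has a \emph{position}, which is a vertex on side $j\bmod2$. We require that a random port of type $j$ at a uniformly random centre has a uniformly distributed position on that side.

A graph $G'$ is \emph{typed} if each vertex has a type in $\{h,h'\}$ and the types of adjacent vertices sum to $k-1$. For odd $k$, every graph can be typed; for even $k$, every bipartite graph can. To \emph{plant $G'$ with multiplicity $m$}, we create $m$ \emph{copies} at each centre. For each copy and each $v\in V(G')$, independently, we choose a random port of the type of $v$ at the centre of the copy. Then, for each copy and each $uv\in E(G')$, we add to $B$ a new edge, called a \emph{rung}, joining the positions of the ports of $u$ and $v$. The result is a multigraph, which is bipartite when $k$ is even.

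\begin{thm}\label{thm:base}
For every $\alpha>0$, there is a $\gamma>0$ such that, for all $\eps>0$ and $M\ge1$, there is a $C$ for which the following holds. For all sufficiently large $k$, there is a bipartite graph $B$ with a port system that has these properties.
\begin{enumerate}
\item[(a)] The graph $B$ has no short cycles, its degrees lie between $1$ and $C$, and $k\le v(B)\le C^k$. Moreover, $M^k|\Gamma|\le e(B)$.
\item[(b)] Let $R\subseteq E(B)$ satisfy $|R|\ge\alpha e(B)$. At each of some $\gamma|\Gamma|$ or more centres, one can mark some of the ports so that:
\begin{itemize}
\item a random port of either type is marked with probability at least $\gamma$;
\item the position of every marked port is incident with an edge of $R$;
\item for independent random ports of types $h$ and $h'$, the probability that both are marked but their positions are not joined by a walk of length $k-1$ in $R$ is at most $\eps$.
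\end{itemize}
\item[(c)] Let $G'$ be a typed graph with no short cycles and maximum degree at most $M$, and suppose that $m|\Gamma|v(G')\le Me(B)$. If $G'$ is planted with multiplicity $m$, then the expected proportion of rungs that lie in a short cycle is at most $\eps$.
\end{enumerate}
\end{thm}

\subsection{Derivation of Theorem~\ref{thm:main}}

The induction requires a robust statement. Call an edge-colouring \emph{admissible} if it has no monochromatic $C_k$. Note that a graph has a colouring with zero colours only if it has no edges.

\begin{prop}\label{prop:robust}
For all $r\ge0$ and $\alpha\in(0,1]$, there are $C\ge1$ and $\eps\in(0,1]$ such that, for all sufficiently large $k$, there is a graph $G$ with a spanning subgraph $B$ that satisfies the following.
\begin{enumerate}
\item[(i)] The graph $G$ has no short cycles, and it is bipartite if $k$ is even.
\item[(ii)] We have $k\le v(G)\le C^k$, $\Delta(G)\le C$, and $e(B)\ge v(G)/2$.
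\item[(iii)] If $W\subseteq V(G)$ and $E_0\subseteq E(G)$ satisfy $e(B[W])\ge\alpha e(B)$ and $|E_0|\le\eps v(G)$, then $G[W]-E_0$ has no admissible $r$-colouring.
\end{enumerate}
\end{prop}

Taking $W=V(G)$ and $E_0=\emptyset$ gives Theorem~\ref{thm:main} for all large $k$. The remaining finitely many values of $k$ are covered by the finiteness of $f_r(k)$, see~\cite{RR}.

\begin{proof}[Proof of Proposition~\ref{prop:robust}]
If $r=0$, let $G=B$ be a matching with $k$ edges and let $\eps=\alpha/4$. Suppose now that $r\ge1$. Let $\gamma\le1$ be given by Theorem~\ref{thm:base} for the density $\alpha/(2r)$. Let $C'$, $\eps'$, $G'$, and $B'$ be given by the inductive assumption for $r-1$ and $\gamma^2/2$. Assign types to the vertices of $G'$ and put $n'=v(G')$.

Consider a function of $n'$ independent variables that changes by at most $C'$ when one variable is changed. By the bounded differences inequality~\cite{McD}, it deviates from its mean by more than $\min\{\gamma^2,\eps'\}n'/4$ with probability at most $e^{-cn'}/2$. Here $c=c(\gamma,C',\eps')>0$ and $k$ is large. Let
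\[
 M_0=\max\{1,4/(c\gamma)\},\qquad M=\max\{C',2M_0\},\qquad \eps_1=\gamma\eps'/(100C'),
\]
and let $B$ be given by Theorem~\ref{thm:base} with parameters $\alpha/(2r)$, $\eps_1$, and $M$. Since $|\Gamma|n'\le e(B)$ by (a), we can choose $m$ so that the number $Z=m|\Gamma|$ of copies satisfies
\[
 M_0e(B)\le Zn'\le2M_0e(B).
\]
Plant $G'$ with multiplicity $m$.

Fix a set $R\subseteq E(B)$ with $|R|\ge\alpha e(B)/(2r)$ and the markings supplied by (b). Consider a copy at one of the centres supplied by (b). Let $W'\subseteq V(G')$ be the set of vertices whose ports are marked. Call an edge of $G'[W']$ \emph{spoiled} if the positions of its ends are not joined by a walk of length $k-1$ in $R$. The copy \emph{succeeds for $R$} if
\[
 e(B'[W'])\ge\gamma^2e(B')/2
\]
and at most $\eps'n'/2$ edges are spoiled. The expectation of $e(B'[W'])$ is at least $\gamma^2e(B')$, where $e(B')\ge n'/2$, and the expected number of spoiled edges is at most $\eps'n'/4$. Thus the copy fails with probability at most $e^{-cn'}$. The copies are independent, so the probability that fewer than $\gamma Z/2$ of them succeed is at most
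\[
 2^Ze^{-c\gamma Zn'/2}\le e^{-c\gamma Zn'/4}\le e^{-e(B)}.
\]
There are at most $2^{e(B)}$ sets $R$. Hence, with probability greater than $1/2$, at least $\gamma Z/2$ copies succeed for every $R$.

The expected number of chosen ports with a given position is at most $\omega=2Zn'/v(B)$, which is bounded independently of $k$. Call a vertex \emph{overloaded} if it is the position of more than $1+\omega/\eps_1$ chosen ports. By Markov's inequality, each chosen port has an overloaded position with probability at most $\eps_1$. Delete all rungs that meet an overloaded vertex or lie in a short cycle, and call the resulting graph $G$. By (c), the expected number of deleted rungs is at most $3\eps_1Ze(G')\le\gamma\eps'Zn'/16$. We may therefore fix an outcome in which at most $\gamma\eps'Zn'/8$ rungs are deleted and at least $\gamma Z/2$ copies succeed for every $R$. Properties (i) and (ii) hold for a suitable $C$.

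Let $\eps=\min\{\alpha/4,\gamma\eps'/16\}$, let $W$ and $E_0$ be as in (iii), and suppose that $G[W]-E_0$ has an admissible $r$-colouring. As $v(G)\le2e(B)\le2Zn'$, we have $|E_0|\le\alpha e(B)/2$ and $|E_0|\le\gamma\eps'Zn'/8$. Some colour, say red, appears on a set $R$ of at least $\alpha e(B)/(2r)$ edges of $B[W]-E_0$. By averaging, some copy that succeeds for $R$ has at most $\eps'n'/2$ rungs that were deleted or lie in $E_0$. Let $E_0'\subseteq E(G')$ consist of the corresponding edges and the spoiled edges, so that $|E_0'|\le\eps'n'$.

Every edge of $G'[W']-E_0'$ corresponds to a rung of $G[W]-E_0$ whose ends are joined by a red walk of length $k-1$ in $B$. Since $G$ has no short cycles, this walk and the rung form a $k$-cycle, so the rung is not red. We thus obtain a colouring of $G'[W']-E_0'$ with $r-1$ colours. It is admissible: a monochromatic $C_k$ would give a monochromatic closed trail of length $k$ in $G$, and any such trail is a $k$-cycle. This contradicts the choice of $G'$.
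\end{proof}

\section{Properties of the generators}\label{sec:generators}

In this section, $q$ is a large power of two and $t$ is an indeterminate. Matrices act on row vectors of length $64$. Let $V\subseteq\F_q^{64}$ be spanned by an even number $2e$ of coordinate vectors. For each decomposition $V=s^+\oplus s^-$ into subspaces of dimension $e$, let $s$ be the matrix that multiplies $s^+$ by $t$, multiplies $s^-$ by $t^{-1}$, and fixes the remaining coordinate vectors. We write $S_q(V)$ for the set of these matrices and put $S_q=S_q(\F_q^{64})$.

These matrices have determinant one and become the identity at $t=1$. The set $S_q$ is closed under inverses and under conjugation by $\SL_{64}(\F_q)$. We have $|S_q|\le q^{4096}$ and $|S_q(V)|\ge q^{2e^2}$. A uniformly random $e$-dimensional subspace of $V$ is complementary to a given one with probability at least $1-2/q$.

Split the coordinates into blocks $V_0$, $V_1$, and $V_2$ of dimensions $60$, $2$, and $2$, in this order. Matrices belonging to different blocks commute, and
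\[
 S_q(V_0)S_q(V_1)S_q(V_2)\subseteq S_q.
\]
We let $V_{(i)}=V_1$ for even $i$ and $V_{(i)}=V_2$ for odd $i$.

\subsection{Pencils}

Consider a decomposition $\F_q^{64}=U^+\oplus U^-\oplus U$ with dimensions $31$, $31$, and $2$. Its \emph{pencil} is the set of all $s\in S_q$ with $s^\pm=U^\pm\oplus\ell^\pm$, where $\ell^+$ and $\ell^-$ are distinct lines in $U$. For example, $abS_q(V_2)$ is a pencil whenever $a\in S_q(V_0)$ and $b\in S_q(V_1)$, and the same holds with $V_1$ and $V_2$ interchanged. The group $\SL_{64}(\F_q)$ acts transitively on pencils by conjugation.

\begin{lemma}\label{lem:pencil}
Let $f\colon S_q\to[0,2]$ and let $\Pi$ be a uniformly random pencil. The expected absolute difference between the averages of $f$ over $\Pi$ and over $S_q$ is $O(q^{-1/2})$.
\end{lemma}

\begin{proof}
Choose $(U^+,U^-,\ell^+,\ell^-)$ uniformly at random. This determines $\Pi$ and a uniformly random $s\in S_q$. Let $f_1=\Ex[f(s)\mid s^-]$. We claim that
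\begin{equation}\label{eq:pencil}
 \big\|\Ex[f(s)-f_1\mid\Pi]\big\|_2\le\sqrt{2/q}.
\end{equation}
It is enough to prove this after conditioning on $\ell^-$ as well as $\Pi$. Given $s^-$, its complements $s^+$ form an affine space over $\mathrm{Hom}(\F_q^{64}/s^-,s^-)$. Varying $\ell^+$ moves $s^+$ along an affine line. The direction of this line is a uniformly random rank-one map, independent of $s^+$.

A nontrivial character of this space corresponds to a nonzero matrix $A$, and it is constant in the direction $u\otimes v$ only if $uAv^{\mathsf T}=0$. For uniformly random nonzero vectors $u$ and $v$, this has probability at most $2/q$. Parseval's identity now gives~\eqref{eq:pencil}, as the variance of $f$ is at most one.

By symmetry, \eqref{eq:pencil} also holds for $f_1-f_2$, where $f_2=\Ex[f_1\mid s^+]$. Given $s^+$, the space $s^-$ is uniform on a proportion at least $1-2/q$ of all $32$-dimensional subspaces. Hence $f_2=\Ex f+O(1/q)$ everywhere, and the lemma follows.
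\end{proof}

\subsection{Counting words}

\begin{lemma}\label{lem:words}
Every matrix is the product of at most $q^{1025L}$ words of length $L$ over $S_q$.
\end{lemma}

\begin{proof}
Write $n=32$. For $g\in\SL_{64}(\F_q[t,t^{-1}])$, let $\deg_jg$ be the largest exponent of $t$ in the wedge product of the first $j$ rows of $g$. Let $\Phi(g)=\sum_{j=1}^{2n}\deg_jg$.

Choose vectors $v_1,\dots,v_{2n}$ over $\F_q[[t^{-1}]]$, with linearly independent constant terms, so that $v_1,\dots,v_j$ span the same space over $\F_q((t^{-1}))$ as the first $j$ rows, for every $j$. Let $F_j$ be the span of the constant terms of $v_1,\dots,v_j$. The matrix $s\in S_q$ multiplies $\bigwedge^is^+\otimes\bigwedge^{j-i}s^-$ by $t^{2i-j}$. The constant term of $v_1\wedge\dots\wedge v_j$ has a nonzero component with $i=j-\dim(F_j\cap s^-)$. Therefore,
\[
 \deg_j(gs)-\deg_jg\ge j-2\dim(F_j\cap s^-).
\]
Let $j_1<\dots<j_n$ be the indices at which $\dim(F_j\cap s^-)$ increases, and put $c=\sum_i(j_i-i)$. Then $\sum_j\dim(F_j\cap s^-)=(3n^2+n)/2-c$, and so
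\[
 \Phi(gs)-\Phi(g)\ge2c-n^2.
\]
There are at most $4^n$ sequences $(j_i)$, and each of them arises from exactly $q^c$ subspaces $s^-$. Hence the sum of $q^{n^2/2-c}$ over all $n$-dimensional subspaces is at most $4^nq^{n^2/2}$.

Let $\Phi'$ be defined in the same way with $t^{-1}$ in place of $t$. It obeys the same estimate with $s^+$ in place of $s^-$. Thus the positive function $\Psi=q^{-(\Phi+\Phi')/2}$ satisfies
\[
 \sum_{s\in S_q}\Psi(gs)\le16^nq^{n^2}\Psi(g)\le q^{1025}\Psi(g).
\]
By Schur's test, the adjacency operator of the Cayley graph defined by $S_q$ has norm at most $q^{1025}$ on $\ell^2$. The number of words in question is an entry of the $L$th power of this operator.
\end{proof}

\subsection{Tracks and jumps}

A \emph{track} is a sequence $T=(a_1,\dots,a_{h+1})$ of elements of $S_q(V_0)$ such that $a_i^+\cap a_{i+1}^-=0$ for all $i$. In a \emph{random track}, each term is chosen uniformly among those permitted by its predecessor. An \emph{arm of type $j$} is a product $w=a_1\cdots a_jb$, where $T$ is a random track and $b\in S_q(V_{(j)})$ is independent and uniform. A \emph{jump} is a product $J=w^{-1}w'$ of two independent arms of types $j,j'\in\{h,h'\}$. Its \emph{length} is $L=j+j'$, so that $k-2\le L\le k$.

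\begin{lemma}\label{lem:jump}
Let $J$ be a jump of length $L$.
\begin{enumerate}
\item[(i)] The matrix $J$ is the product of a random word of length $L$ over $S_q$ that takes each value with probability at most $q^{-1799L}$.
\item[(ii)] For $x>0$, the probability that all entries of $J$ have degree at most $L-x$ is at most $q^{-x/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $b_i\in S_q(V_{(i)})$ for $0\le i<j$ and put $b_j=b$. Then $b_0^{-1}w$ is the product of the letters $b_{i-1}^{-1}a_ib_i\in S_q$. Treating $w'$ in the same way, with the same $b_0$, gives a word for $J$. This word determines the $L$ terms of the two tracks that it involves. Each term takes any given value with conditional probability at most $2q^{-1800}$, which proves (i).

For (ii), take a nonzero vector $v\in a_j^-$ and follow the leading coefficient of
\[
 va_j^{-1}\cdots a_1^{-1}a_1'\cdots a_{j'}'
\]
as the factors are applied. The blocks $V_1$ and $V_2$ play no role. After $a_i^{-1}$ has been applied, the leading coefficient lies in $a_i^-$, and hence outside $a_{i-1}^+$. So each of the first $j$ factors raises the degree by one.

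Say that $a_i'$ \emph{fails} if the current leading coefficient lies in $a_i'^-$. This has conditional probability at most $1/q$, and it lowers the degree by at most one. If $a_i'$ does not fail, then the degree rises by one and the new leading coefficient lies in $a_i'^+$, so no later factor fails. The final degree can therefore be at most $L-x$ only if the first $\lceil x/2\rceil$ factors $a_i'$ all fail.
\end{proof}

\section{The construction}\label{sec:construction}

\subsection{Parameters}

Fix $\alpha$, $\eps$, and $M$ as in Theorem~\ref{thm:base}. Let $q_0$ be a sufficiently large power of two, put
\[
 q=q_0^{8192}\qquad\text{and}\qquad Q=q^{4097},
\]
and let $k$ be sufficiently large in terms of $q$. From now on, $o(1)$ denotes a quantity that tends to zero as $q_0\to\infty$, uniformly in all large $k$.

Let $\F$ be the field of order $q^{10^5k}$. We substitute for $t$ an element that generates $\F$ over $\F_2$.

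\begin{fact}\label{fact:injective}
The substitution is injective on matrices over $\F_q[t,t^{-1}]$ whose exponents lie in $[-51k,51k]$.
\end{fact}

This holds because $t$ has degree $10^5k$ over $\F_q$. Define
\[
 \Gamma=\SL_{64}(\F),\quad K=\SL_{64}(\F_q),\quad K_0=\SL_{64}(\F_{q_0}),\quad S=S_q,\quad \Xi=K_0S_{q_0}.
\]
The set $\Xi$ is closed under inverses, $|\Xi|\le q$, and both $|\Xi||S|$ and $|K|$ are at most $Q$. By Fact~\ref{fact:injective} and specialisation at $t=1$, every element of $\Xi$ has a unique factorisation in $K_0S_{q_0}$. For the same reason, the cosets $sK$ with $s\in S$ are distinct.

\subsection{The skeleton}

Let $H$ be the bipartite multigraph whose sides $0$ and $1$ are copies of $\Gamma/K$, defined as follows. For every $\xi\in\Xi$ and every pair of cosets of the form $(xK,xsK)$ with $s\in S$, it has an edge from $xK$ on side $0$ to $\xi xsK$ on side $1$.

Once a representative $x$ of a vertex on either side is chosen, the edges at that vertex correspond bijectively to \emph{labels} $(\xi,s)\in\Xi\times S$, and the edge labelled $(\xi,s)$ leads to $\xi xsK$. Replacing $x$ by $x\kappa$ replaces $s$ by $\kappa^{-1}s\kappa$. In particular, $H$ is $|\Xi||S|$-regular. By K\H{o}nig's theorem, it has a proper edge-colouring with colours $1,\dots,|\Xi||S|$; we fix one.

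\subsection{The fibres}

We need the following two results.

\begin{thm}[\cite{LPS}]\label{thm:LPS}
Let $p,\nu\equiv1\pmod4$ be primes, with $\nu$ sufficiently large in terms of $p$ and with $p$ a quadratic non-residue modulo $\nu$. There is a $(p+1)$-regular bipartite graph on $\nu(\nu^2-1)$ vertices whose girth is at least $4\log_p\nu-\log_p4$ and whose biadjacency matrix has second singular value at most $2\sqrt p$.
\end{thm}

\begin{thm}[\cite{KLS}]\label{thm:KLS}
For any finitely many real column vectors $u_i$ of the same dimension, there are signs $\eps_i\in\{\pm1\}$ such that
\[
 \Big\|\sum_i\eps_iu_iu_i^{\mathsf T}\Big\|\le4\Big\|\sum_i|u_i|^2u_iu_i^{\mathsf T}\Big\|^{1/2}.
\]
\end{thm}

By the prime number theorem for arithmetic progressions, there is a prime $p\equiv1\pmod4$ with $Q^5\le p+1\le2Q^5$. Put $d=(p+1)/Q$. By the same theorem and quadratic reciprocity, we can choose $\nu$ as in Theorem~\ref{thm:LPS} so that $N=\nu(\nu^2-1)/2$ satisfies
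\begin{equation}\label{eq:N}
 (d/q^2)^k\le N\le2(d/q^2)^k.
\end{equation}
Let $Y$ be the resulting graph. Its sides $Y_0$ and $Y_1$ have size $N$. Since $\nu\ge Q^{1.33k}$ and $p\le Q^{5.1}$, the graph $Y$ has no short cycles. Let $\lambda=41/\sqrt d$, and let $J_N$ be the $N\times N$ matrix with all entries $1/N$.

\begin{lemma}\label{lem:split}
The edges of $Y$ can be partitioned into spanning subgraphs $Y^1,\dots,Y^Q$ whose degrees lie in $[d/2,2d]$ and whose biadjacency matrices $A_c$ satisfy $\|A_c/d-J_N\|\le\lambda$.
\end{lemma}

\begin{proof}
Recall that $Q$ is a power of two. Let $A$ be the biadjacency matrix of $Y$ and put $d_i=(p+1)/2^i$. We halve $Y$ repeatedly. After $i$ rounds, each piece will have degrees within $40\sqrt{d_i}$ of $d_i$ and a biadjacency matrix within $40\sqrt{d_i}$ of $A/2^i$ in operator norm.

Given such a piece, apply Theorem~\ref{thm:KLS} to the indicator vectors of its edges. Its degrees are at most $2d_i$, so the resulting signed sum has norm at most $4\sqrt{8d_i}$. The diagonal of this sum lists the signed degrees, and its off-diagonal block is the signed biadjacency matrix. Splitting the edges according to their signs therefore gives errors of at most
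\[
 20\sqrt{d_i}+2\sqrt{8d_i}\le40\sqrt{d_{i+1}},
\]
as required. Finally, $\|A/Q-dJ_N\|\le2\sqrt p/Q\le\sqrt d$.
\end{proof}

We now define $B$. Its side $i$ is $(\Gamma/K)\times Y_i$. For each edge $xx'$ of $H$, of colour $c$, and each edge $yy'$ of $Y^c$, with $x$ and $y$ on side $0$, we join $(x,y)$ to $(x',y')$. We say that this edge lies \emph{over} the edge $xx'$.

The projection from $B$ to $Y$ is injective on the edges at each vertex, so $B$ has no short cycles. Its degrees lie between $D/2$ and $2D$, where $D=|\Xi||S|d$. Since $v(B)=2N|\Gamma|/|K|$ and $N\ge|K|M^k$, part (a) of Theorem~\ref{thm:base} holds with a constant $C=C(q)$.

\subsection{Layers, links, and ports}

Let $P_1=\SL(V_0\oplus V_2)$ and $P_2=\SL(V_0\oplus V_1)$, both over $\F_{q_0}$ and viewed as subgroups of $K_0$. Fix a diagonal matrix $s_*\in S_{q_0}(V_0)$ whose first two diagonal entries are $t$ and $t^{-1}$.

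The \emph{detour graph} $\cD$ is the following bipartite multigraph. Its \emph{even} vertices are the cosets $P_1\sigma$, its \emph{odd} vertices are the cosets $P_2\sigma$, and each $\sigma\in\Gamma$ is an edge joining $P_1\sigma$ to $P_2s_*\sigma$. For $i\in\{1,2\}$, define
\[
 L(P_i\sigma)=K_0S_{q_0}(V_i)\sigma.
\]
This is well defined because $P_i$ commutes with $S_{q_0}(V_i)$. If $z$ and $z'$ are adjacent in $\cD$, then $g'g^{-1}\in\Xi$ for all $g\in L(z)$ and $g'\in L(z')$.

Let $T$ be a track, let $0\le i\le h+1$, and let $z$ be a vertex of $\cD$ with the parity of $i$. The \emph{layer at time $i$ over $z$} is the set
\[
 L(z)\times S_q(V_{(i)})\times Y_{i\bmod2}.
\]
Its element $(g,b,y)$ has \emph{position} $(ga_1\cdots a_ibK,\,y)\in V(B)$. Different elements may have the same position. All layers have the same size $\Lambda=\tau N$, where $\tau$ does not depend on $k$. We write $\mu(X)=|X|/\Lambda$ for the \emph{density} of a subset $X$ of a layer.

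For $1\le i\le h+1$ and $\sigma\in\Gamma$, the \emph{link} $(T,i,\sigma)$ is a bipartite graph between the layers at times $i-1$ and $i$ over the two ends of the edge $\sigma$. Let $(g,b,y)$ lie in the earlier layer and $(g',b',y')$ in the later one. Consider the edge of $H$ that has the label $(g'g^{-1},\,b^{-1}a_ib')$ with respect to the representative $ga_1\cdots a_{i-1}b$. The two elements are adjacent in the link if an edge of $B$ over this edge joins their positions. Walks along links thus project to walks in $B$.

Put $\Delta=\tau d$. The biadjacency matrix $A$ of a link is a $\tau\times\tau$ array of the matrices from Lemma~\ref{lem:split} or of their transposes. Hence
\begin{equation}\label{eq:spectral}
 \|A/\Delta-J_\Lambda\|\le\lambda.
\end{equation}
In particular, any subsets $X$ and $X'$ of its two layers satisfy
\begin{equation}\label{eq:mixing}
 e(X,X')\le\Delta\Lambda\big(\mu(X)\mu(X')+\lambda\big).
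\end{equation}

The set of centres is $\Gamma$. A random port of type $j$ at $\sigma$ consists of a random track and a uniformly random element of its layer at time $j$ over the appropriate end of the edge $\sigma$. Its position has the form
\begin{equation}\label{eq:port}
 (\zeta\sigma wK,\,y),
\end{equation}
where $w$ is an arm of type $j$, $y$ is uniform in $Y_{j\bmod2}$, and $\zeta\in\Gamma$. The variables $\zeta$, $w$, and $y$ are independent, and their laws do not depend on $\sigma$. If $\sigma$ is uniform, then so is the position, and we have a port system.

\section{Walks in dense subgraphs}\label{sec:walks}

\subsection{Outline}

This section proves part (b) of Theorem~\ref{thm:base}. Fix $R\subseteq E(B)$ with $|R|\ge\alpha e(B)$ and put $\rho=\alpha/16$. Repeatedly remove from $R$ all edges at a vertex whose degree is positive but smaller than $2\rho D$. As $e(B)\ge Dv(B)/4$, at least $2\rho Dv(B)$ edges remain. We call them \emph{red}, and we call an edge of a link red if it projects to a red edge. Let $W$ be the set of vertices that meet a red edge. Every vertex of $W$ has red degree at least $2\rho D$, and $W$ contains a proportion at least $2\rho$ of each side.

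We first show that, in most links, almost all elements with positions in $W$ have many red neighbours. The exceptional links are too frequent for a union bound along a track, so we use the detour graph to go around them. We then show that red walks along the remaining links spread out quickly.

\subsection{Faulty links}

An element of a link is \emph{weak} if its position lies in $W$ and it has fewer than $\rho\Delta$ red neighbours in the link.

\begin{lemma}\label{lem:faulty}
There is a $\theta=o(1)$ such that the following holds. Call a link \emph{faulty} if the weak elements have density greater than $\theta$ in one of its two layers. For all $T$ and $i$, the link $(T,i,\sigma)$ is faulty for at most $2\theta|\Gamma|$ values of $\sigma$.
\end{lemma}

\begin{proof}
Fix one of the two times $j\in\{i-1,i\}$. Choose $\sigma$ uniformly, and then choose an element $(g,b,y)$ of the layer at time $j$ uniformly. We have $g=\kappa b_*\sigma$ or $g=\kappa b_*s_*\sigma$, where $\kappa\in K_0$ and $b_*\in S_{q_0}(V_{(j)})$ are uniform. The product $x=ga_1\cdots a_jb$ is uniform in $\Gamma$ and independent of $(\kappa,b_*,b,y)$.

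With respect to $x$, the edges of $H$ that the link uses at this element have the set of labels
\[
 K_0(\kappa\Pi_0\kappa^{-1})\times\Pi,
\]
where $\Pi_0\subseteq S_{q_0}$ and $\Pi\subseteq S_q$ are pencils determined by $b_*$ and $b$, respectively. Condition on the position $(xK,y)$ and write $x=x_0\kappa_1$ for a fixed representative $x_0$. Then $\kappa_1$ is uniform in $K$, and passing to $x_0$ replaces $\Pi$ by $\kappa_1\Pi\kappa_1^{-1}$. The two pencils are therefore independent and uniformly distributed.

For a label $(\xi,s)$, let $f(\xi,s)\in[0,2]$ be the number of red edges at our position that lie over the corresponding edge of $H$, divided by $d$. If the position lies in $W$, then $f$ has average at least $2\rho$. Average $f$ over the factor $K_0$ and apply Lemma~\ref{lem:pencil} to each of the two pencils in turn. By Markov's inequality, the element is weak with probability $O(q_0^{-1/2}/\rho)$. Let $\theta^2$ be this bound and apply Markov's inequality once more.
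\end{proof}

\subsection{Routes}

Let $E_{ij}(u)$ be the elementary matrix with entry $u$ in position $(i,j)$. Ershov and Jaikin-Zapirain~\cite{EJ} proved that the group generated by the elementary $64\times64$ matrices over $\mathbb Z[x]$ has property~(T). We use the following standard consequence.

\begin{thm}[\cite{EJ}]\label{thm:T}
There is an absolute constant $c_0>0$ such that the following holds. If the finite field $\F$ is generated as a ring by $u$, and $f\colon\SL_{64}(\F)\to\mathbb R$ has mean zero, then left translation by one of the matrices $E_{ij}(1)$ and $E_{ij}(u)$ moves $f$ by at least $c_0\|f\|_2$ in the $\ell^2$-norm.
\end{thm}

\begin{lemma}\label{lem:gap}
The second singular value of the normalised biadjacency matrix of $\cD$ is at most $1-c_1$, where $c_1>0$ is an absolute constant.
\end{lemma}

\begin{proof}
Put $P=s_*^{-1}P_2s_*$. View functions on the two sides of $\cD$ as functions on its edge set $\Gamma$. They are then the left $P_1$-invariant and the left $P$-invariant functions. Suppose that $f$ is $P_1$-invariant, has mean zero and norm one, and that its projection onto the $P$-invariant functions has norm at least $1-c_1$. Then every element of $P_1\cup P$ moves $f$ by at most $2\sqrt{2c_1}$.

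Let $\delta$ be the diagonal matrix with entries $t^{-1}$ on $V_1$ and $1$ elsewhere. The set $P_1\cup P$ contains the conjugates $\delta^{-1}E\delta$ of
\[
 E=E_{12}(t^{-2})\qquad\text{and}\qquad E=E_{1j}(1),\ E_{j1}(1)\quad(j\ne1).
\]
Indeed, those that involve $V_1$ and the first one lie in $P$, and the others lie in $P_1$. The matrices $E_{1j}(1)$ and $E_{j1}(1)$ generate the fixed finite group $\SL_{64}(\F_2)$, which contains all permutation matrices. Hence the $\delta$-conjugate of each $E_{ij}(1)$ and each $E_{ij}(t^{-2})$ is a product of boundedly many elements of $P_1\cup P$. Conjugation by $\delta$ is an automorphism of $\Gamma$, and $t^{-2}$ generates $\F$. For small $c_1$, this contradicts Theorem~\ref{thm:T}.
\end{proof}

A \emph{route} for a pair $(\sigma,T)$ is a walk $z_0,\dots,z_{h+1}$ in $\cD$, with edges $\sigma_1,\dots,\sigma_{h+1}$, such that $z_0=P_1\sigma$, both $z_h$ and $z_{h+1}$ are ends of the edge $\sigma$, and none of the links $(T,i,\sigma_i)$ is faulty.

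\begin{lemma}\label{lem:route}
For every track $T$, the pair $(\sigma,T)$ has a route for all but $o(|\Gamma|)$ values of $\sigma$.
\end{lemma}

\begin{proof}
Let $e=\lfloor h/2\rfloor$. We walk $e$ steps from $P_1\sigma$, return along the same edges, and take the last one or two steps along the edge $\sigma$. By Lemma~\ref{lem:faulty}, these last steps fail for a proportion at most $4\theta$ of all $\sigma$.

For $1\le i\le e$, call an edge $\sigma'$ \emph{$i$-forbidden} if one of the links $(T,i,\sigma')$ and $(T,2e+1-i,\sigma')$ is faulty. The proportion of such edges is at most $4\theta$. Let $X_e=\emptyset$. Given $X_i$, let $X_{i-1}$ be the set of vertices with the parity of $i-1$ all of whose edges are $i$-forbidden or lead to $X_i$. Let $x_i$ be the relative size of $X_i$ in its side. Counting the edges at $X_{i-1}$ with the help of Lemma~\ref{lem:gap} gives
\[
 x_{i-1}\le4\theta+x_{i-1}x_i+(1-c_1)\sqrt{x_{i-1}x_i}.
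\]
We may assume that $8\theta/c_1\le c_1/2$. Then $x_i\le8\theta/c_1$ implies $x_{i-1}\le8\theta/c_1$, and so $x_0=o(1)$. From each even vertex outside $X_0$, there is a walk of length $e$ whose $i$th edge is not $i$-forbidden.
\end{proof}

\subsection{Walks along a route}

Let $\Lambda_0$ be the layer at time $0$ over $P_1\sigma$. Neither this layer nor the positions of its elements depend on the track. Call $\sigma$ \emph{good} if the elements of $\Lambda_0$ with positions in $W$ have density at least $\rho$ and, with probability at least $1/2$ over a random track $T$, the pair $(\sigma,T)$ has a route. The first condition holds for a proportion at least $\rho$ of all centres, and the second fails for a proportion $o(1)$. Hence at least $\rho|\Gamma|/2$ centres are good.

Fix a good centre, a track, and a route, and denote the layers along the route by $\Lambda_0,\dots,\Lambda_{h+1}$. Below, constants do not depend on $q$ or $k$.

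\begin{fact}\label{fact:step}
Let $X$ and $A$ be subsets of consecutive layers. Suppose that $\mu(X)\ge x$, that every element of $X$ has at least $a\Delta$ red neighbours in $A$, and that $\lambda\le ax/4$. Then the elements of $A$ with at least $ax\Delta/2$ red neighbours in $X$ have density at least $a/4$.
\end{fact}

\begin{proof}
These elements meet at least $a\mu(X)\Delta\Lambda/2$ of the red edges between $X$ and $A$. By~\eqref{eq:mixing}, their density is at least $a/2-\lambda/x$.
\end{proof}

\begin{lemma}\label{lem:sets}
There are sets $A_i\subseteq\Lambda_i$, whose elements have positions in $W$, with the following properties.
\begin{enumerate}
\item[(i)] The sets $A_0$, $A_h$, and $A_{h+1}$ have density at least $\rho/4$.
\item[(ii)] For $i\le h-3$, every element of $A_i$ has at least $\beta_0\Delta$ red neighbours in $A_{i+1}$, where $\beta_0=\beta_0(\rho)>0$.
\item[(iii)] For every constant $c>0$, there is a constant $\beta=\beta(\rho,c)>0$ for which the following holds. If $i\le h-3$ and $Z_i\subseteq A_i$ has density at least $c$, then there are sets $Z_j\subseteq A_j$, for $i<j\le h+1$, such that every element of $Z_j$ has at least $\beta\Delta$ red neighbours in $Z_{j-1}$. Moreover, $\mu(A_j\setminus Z_j)=o(1)$ for $j\in\{h,h+1\}$.
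\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_i$ be the set of elements of $\Lambda_i$ with positions in $W$. Applying Fact~\ref{fact:step} to the elements that are not weak, we find by induction that $\mu(W_i)\ge\rho/4$ for all $i$. For $X\subseteq\Lambda_{h-2}$ and $X'\subseteq\Lambda_{h-1}$, put
\[
 \delta(X,X')=\frac{e_{\mathrm{red}}(X,X')}{\Delta\Lambda\,\mu(X)\mu(X')}.
\]
Then $\delta(W_{h-2},W_{h-1})\ge\delta_0$, where $\delta_0=\rho^2/8$. Let $\eps_0=\rho/100$.

Start with the pair $(W_{h-2},W_{h-1})$. Suppose that the current pair has subsets of relative size at least $\eps_0$ on which $\delta$ is less than half its current value. By averaging, we may take their relative sizes to be at most $2\eps_0$. These subsets and their complements split the pair into four parts, and on one of the other three $\delta$ is larger by a factor of at least $1+\eps_0^2/2$. We pass to that part.

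By~\eqref{eq:mixing}, we have $\delta\le2$ as long as both densities exceed a positive constant. The process therefore stops after a number of rounds bounded in terms of $\rho$. It produces sets $A_{h-2}$ and $A_{h-1}$, of density at least $\gamma_0=\gamma_0(\rho)\in(0,\rho/4]$, such that
\begin{equation}\label{eq:regular}
 \delta(X,X')\ge\delta_0/2
\end{equation}
for all $X\subseteq A_{h-2}$ and $X'\subseteq A_{h-1}$ of relative size at least $\eps_0$.

We define the other sets by moving away from this pair in both directions. If $A_{i'}$ has been defined and $\Lambda_i$ is the next layer, let $A_i$ consist of the elements of $\Lambda_i$ with at least $\rho\mu(A_{i'})\Delta/4$ red neighbours in $A_{i'}$. Fact~\ref{fact:step}, applied to the elements of $A_{i'}$ that are not weak, gives $\mu(A_i)\ge\rho/4$. This proves (i), and (ii) with $\beta_0=\rho\gamma_0/4$.

For (iii), suppose that $Z_j$ has been defined, where $j\le h-3$, and that its density is at least $c'=\min\{c,\rho\gamma_0/16\}$. Apply Fact~\ref{fact:step} with $x=c'$ and $a=\rho\mu(A_{j+1})/4$. It yields a set $Z_{j+1}$ of relative size at least $\rho/16$ in $A_{j+1}$, and hence of density at least $c'$. In particular, $Z_{h-2}$ has relative size at least $\eps_0$ in $A_{h-2}$. Let $Z_{h-1}$ consist of the elements of $A_{h-1}$ with at least $\delta_0c'\Delta/4$ red neighbours in $Z_{h-2}$. By~\eqref{eq:regular}, its complement in $A_{h-1}$ has relative size less than $\eps_0$.

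Finally, for $j=h$ and then $j=h+1$, let $Z_j$ consist of the elements of $A_j$ with at least $\rho\mu(A_{j-1})\Delta/8$ red neighbours in $Z_{j-1}$. Every other element of $A_j$ has at least that many red neighbours in $A_{j-1}\setminus Z_{j-1}$, a set of density at most $\eps_0\mu(A_{j-1})$. By~\eqref{eq:mixing},
\[
 \mu(A_j\setminus Z_j)\cdot(\rho/8-\eps_0)\cdot\mu(A_{j-1})\le\lambda,
\]
and so $\mu(A_j\setminus Z_j)=o(1)$.
\end{proof}

For each good $\sigma$ and each track $T$ that has a route, fix a route and the sets $A_i(T)$ given by Lemma~\ref{lem:sets}.

\begin{lemma}\label{lem:connect}
Let $\eta>0$ be a constant and suppose that $\mu(A_0(T)\cap A_0(T'))\ge\eta$. Then, for all but $o(\Lambda^2)$ pairs in $A_h(T)\times A_{h'}(T')$, the two positions are joined by a red walk of length $k-1$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:sets}(iii) to $T$ with $Z_0=A_0(T)\cap A_0(T')$. We may assume that $\beta\le\beta_0$. Fix $u\in Z_h$ and take a random red walk from $u$ through the sets
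\[
 Z_{h-1},\ \dots,\ Z_0,\ A_1(T'),\ \dots,\ A_{h-3}(T'),
\]
choosing at each step a uniformly random red neighbour in the next set. There are always at least $\beta\Delta$ choices. If $\pi$ and $\pi'$ are the distributions of two consecutive steps, then~\eqref{eq:spectral} gives
\[
 \|\pi'\|_2\le\beta^{-1}\big(\Lambda^{-1/2}+\lambda\|\pi\|_2\big).
\]
The walk has $2h-3\ge k-5$ steps, and $\lambda/\beta\le\sqrt{q/d}\le1/2$. Hence its final distribution has $\ell^2$-norm at most
\[
 \frac2\beta\,\Lambda^{-1/2}+\Big(\frac qd\Big)^{(k-5)/2}\le\frac3\beta\,\Lambda^{-1/2},
\]
because $(q/d)^{k-5}\Lambda\le2\tau d^5q^{-k-5}\le1$ by~\eqref{eq:N}.

By the Cauchy--Schwarz inequality, the support of this distribution is a subset of $A_{h-3}(T')$ of density at least $\beta^2/9$. Applying Lemma~\ref{lem:sets}(iii) to this support, we reach all but $o(\Lambda)$ elements of $A_{h'}(T')$. The total length of these walks is $h+h'=k-1$. Since $\mu(A_h(T)\setminus Z_h)=o(1)$, the lemma follows.
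\end{proof}

\subsection{Marking the ports}\label{sec:marking}

Fix a good centre and put $\eta=\rho\eps/32$. If $T$ has no route, let all the sets $A_i(T)$ be empty. For $x\in\Lambda_0$ and independent random tracks $T$ and $T'$, define
\begin{align*}
 \varphi(x)&=\Pr\big(x\in A_0(T)\big),\\
 \psi(x)&=\Pr\big(x\in A_0(T)\cap A_0(T')\text{ and }\mu(A_0(T)\cap A_0(T'))<\eta\big).
\end{align*}
The average of $\varphi$ is at least $\rho/8$ and the average of $\psi$ is at most $\eta$. Hence some $x$ satisfies
\[
 \varphi(x)-\frac{\rho}{16\eta}\,\psi(x)\ge\frac{\rho}{16}.
\]
For this $x$, we have $\varphi(x)\ge\rho/16$ and $\psi(x)\le16\eta/\rho=\eps/2$.

Recall that a port of type $j$ consists of a track $T$ and an element of a layer. By the definition of a route, this layer is $\Lambda_j$. Mark the port if $x\in A_0(T)$ and its element lies in $A_j(T)$. A random port is then marked with probability at least $\rho^2/64$, and marked ports have positions in $W$. By Lemma~\ref{lem:connect}, the probability that two independent ports of types $h$ and $h'$ are marked but not joined is at most $\psi(x)+o(1)\le\eps$. This proves part (b) of Theorem~\ref{thm:base} with $\gamma=\rho^2/64$. \qed

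\section{Short cycles}\label{sec:cycles}

\subsection{Runs and patterns}

It remains to prove part (c) of Theorem~\ref{thm:base}. Fix an edge $e$ of $G'$ and choose a copy uniformly at random. We show that the corresponding rung lies in a short cycle with probability $o(1)$. Put
\[
 \omega=\frac{m|K|v(G')}N=\frac{2m|\Gamma|v(G')}{v(B)}\le2MD\le Q^6.
\]

Consider a short cycle through this rung. Call two consecutive rungs of the cycle \emph{linked} if they belong to the same copy and the ends at which they meet come from the same vertex of $G'$. A \emph{run} is a maximal sequence of linked rungs. As $G'$ has no short cycles, no run is closed, and each run comes from a path in $G'$. The cycle thus consists of $i\ge1$ runs, the first of which contains our rung, alternating with $i$ walks in $B$. These walks may have length zero.

The $2i$ ends of the runs are distinct pairs of a copy and a vertex of $G'$. Indeed, two equal ends would be the same vertex of the cycle, and the two rungs there would be linked. The ports of these ends are therefore independent.

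A \emph{pattern} specifies the lengths of the runs and walks and the paths in $G'$ from which the runs come. We first choose the lengths, in at most $k4^k$ ways. Given the lengths, there are at most $kM^kv(G')^{i-1}$ choices for the paths. For each pattern, we bound the expected number of ways to complete it to a cycle. In doing so, we treat the $2i$ ports as independent for all choices of the copies, which only adds nonnegative terms.

Follow the cycle, keeping a representative in $\Gamma$ of the current vertex of $H$. By~\eqref{eq:port}, we may start with $x=\zeta\sigma w$. This element is uniform in $\Gamma$ and independent of the variables $(\zeta,w,y)$ of all the ports. There are three kinds of move.
\begin{itemize}
\item A run from $u$ to $v$ multiplies the representative on the left by $\zeta_v\zeta_u^{-1}$ and on the right by the jump $w_u^{-1}w_v$.
\item An edge of $B$ with label $(\xi,s)$ multiplies it on the left by $\xi$ and on the right by $s$. Given the label, there are at most $2d$ such edges.
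\item Suppose that a new run starts from $u\in V(G')$ at the current vertex $(x'K,y')$. For each $\kappa\in K$, exactly $m$ copies satisfy $\zeta_u\sigma w_u=x'\kappa$, and $y_u=y'$ with probability at most $1/N$.
\end{itemize}
The final $Y$-coordinate agrees with the initial one with probability at most $1/N$. Consequently, the expected number of completions is at most
\[
 \Big(\frac{m|K|}N\Big)^{i-1}\cdot\frac{(2d)^k}N\cdot\sum_{\text{labels}}\Pr\big(gx\bar w\in xK\big).
\]
Here the sum is over the labels of all edges of the $i$ walks, and $g$ is the product of all the left multipliers. Further,
\[
 \bar w=J_1U_1\,\kappa_2J_2U_2\cdots\kappa_iJ_iU_i,
\]
where the $J_l$ are independent jumps, $U_l$ is the product of the labels from $S$ along the $l$th walk, and the $\kappa_l$ are uniform in $K$. The element $x$ is independent of $(g,\bar w)$.

By~\eqref{eq:N}, $(2d)^k/N\le(2q^2)^k$. Summing over patterns, we see that the expected number of cycles of any given kind is at most the largest value, over the relevant patterns, of
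\begin{equation}\label{eq:count}
 q^{3k}\,\omega^{i-1}\sum_{\text{labels}}\Pr\big(gx\bar w\in xK\text{, and the cycle is of this kind}\big).
\end{equation}

\subsection{The three cases}

\noindent\textbf{Case 1: $g\ne1$.}
Since $\F$ has characteristic two, the only scalar matrix in $\Gamma$ is the identity. Thus $g$ fails to commute with some off-diagonal matrix unit, and its conjugates by the $|\F|$ corresponding elementary matrices are distinct. It follows that
\[
 \Pr\big(x^{-1}gx\in K\bar w^{-1}\big)\le|K|/|\F|.
\]
There are at most $Q^k$ choices of labels, so~\eqref{eq:count} is at most $Q^{8k}q^{-10^5k}=o(1)$.

\medskip
\noindent\textbf{Case 2: $g=1$ and $i\ge2$.}
Now $\bar w\in K$. Let $i'=\min\{i,50\}$. Fix the $\kappa_l$, the labels from $\Xi$, and, if $i>50$, all jumps and labels that come after $U_{50}$. Write $J_1,\dots,J_{i'}$ as words by Lemma~\ref{lem:jump}(i), and let $L\ge i'(k-2)$ be their total length. Move $\kappa_2,\dots,\kappa_{i'}$ to the right by conjugating the letters that they pass; this is a bijection on words.

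The part of $\bar w$ up to $U_{i'}$ then becomes a word over $S$ of some fixed length, which is at most $k+L\le51k$. Its product must take one of at most $|K|$ values in $\Gamma$. By Fact~\ref{fact:injective} and Lemma~\ref{lem:words}, there are at most $|K|q^{1025(k+L)}$ such words. Each of them determines the labels in $U_1,\dots,U_{i'}$ and the words of the $i'$ jumps. Summing over these labels therefore gives at most
\[
 |K|\,q^{1025(k+L)}\,q^{-1799L}\le Q\,q^{1025k-774i'(k-2)}.
\]
If $i\le50$, then the labels from $\Xi$ contribute a factor of at most $q^k$, and~\eqref{eq:count} is at most
\[
 Q^{301}q^{1029k-1548(k-2)}=o(1).
\]
If $i>50$, then the remaining labels contribute at most $Q^k$ and $\omega^{i-1}\le Q^{6k}$, so~\eqref{eq:count} is at most
\[
 Q^{7k+1}q^{1028k-38700(k-2)}=o(1),
\]
because $7\cdot4097+1028<38700$.

\medskip
\noindent\textbf{Case 3: $g=1$ and $i=1$.}
Here we bound the probability directly, without~\eqref{eq:count}. Suppose that the run has length $l$. There are at most $lM^l$ choices for its path in $G'$, and the word $U_1$ has length at most $k-1-l$. Since $J_1U_1\in K$, Fact~\ref{fact:injective} shows that all entries of $J_1$, viewed as Laurent polynomials, have degree at most $k-1-l$.

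The jump $J_1$ has length exactly $k-1$ if $l=1$, and at least $k-2$ in general. In either case, its degree falls short of its length by at least $l/2$. By Lemma~\ref{lem:jump}(ii), the probability that there is a cycle of this kind is at most
\[
 \sum_{l\ge1}lM^lq^{-l/4}=o(1).
\]

\medskip
The three cases together show that our rung lies in a short cycle with probability $o(1)$, which is at most $\eps$ when $q_0$ is large. This proves part (c) and completes the proof of Theorem~\ref{thm:base}. \qed

\end{document}
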